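# Zeros of the stochastic heat equation with a wall: proof of the Dalang–Mueller–Zambotti conjectures

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the maximal number of simultaneous zeros of the Bessel SPDE of dimension $\delta\ge3$ is almost surely $\lceil 4/(\delta-2)\rceil-1$. This settles both conjectures of Dalang, Mueller and Zambotti (2006). The result also holds for multiplicative noise, and we compute the Hausdorff dimension of the set of times with $k$ zeros. The method further shows that every point is polar for elliptic nonlinear stochastic heat systems in the critical dimension six.

## 1. Results

Let $L=\partial_t-\frac12\partial_x^2$, let $\xi$ be space-time white noise, and let $C^+$ be the nonnegative continuous functions on $[0,1]$ vanishing at $0$ and $1$. For $\delta\ge3$ put $c=(\delta-1)(\delta-3)/8$ and consider

$$Lu=cu^{-3}+\eta+g(u)+\sigma(u)\xi,\qquad u\ge0,\quad u(t,0)=u(t,1)=0,\quad u_0\in C^+ .\tag{1}$$

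Here $\eta\ge0$ is a measure carried by $\{u=0\}$, the functions $g,\sigma$ are bounded and Lipschitz, and $\sigma(0)=1$. In the *additive case* $g=0$, $\sigma=1$, this is the reflected equation of Nualart and Pardoux [NP] when $\delta=3$. When $\delta>3$ it is Zambotti's Bessel SPDE [Z2], for which $\eta=0$. Set

$$\zeta_t=\#\{x\in(0,1):u(t,x)=0\},\qquad \zeta=\sup_{0<t\le1}\zeta_t .$$

**Previous results.** A drift $u^{-\alpha}$ prevents zeros if $\alpha>3$ and does not if $\alpha<3$ (Mueller [M1], Mueller–Pardoux [MP]). For the borderline equation (1) in the additive case, Dalang, Mueller and Zambotti [DMZ] proved:

- $\zeta\le4/(\delta-2)$ almost surely;
- $\mathbb P(\zeta\ge1)>0$ for $\delta\le5$, and $\mathbb P(\zeta\ge3)>0$ for $\delta=3$.

They conjectured [DMZ, §2] that $\zeta<4/(\delta-2)$ almost surely, and that the largest integer allowed by this strict inequality is attained with positive probability. Their bounds match for $\delta\in(4,5]$ and $\delta>6$ only. Their upper bound is the one quoted in later work [EZ], and I know of no improvement.

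**Theorem 1.** *For $k\ge1$ let $\mathcal T_k=\{t>0:\zeta_t\ge k\}$ and $d_k=1-k(\delta-2)/4$. For every $u_0\in C^+$, the solution of (1) almost surely satisfies:*

*(a) If $d_k\le0$, then $\mathcal T_k=\emptyset$.*

*(b) If $d_k>0$, then $\dim_H(\mathcal T_k\cap I)=d_k$ for every nonempty open interval $I\subset(0,\infty)$.*

Both conjectures follow, the second with probability one:

| $\delta$ | $[3,10/3)$ | $[10/3,4)$ | $[4,6)$ | $[6,\infty)$ |
|---|---|---|---|---|
| $\zeta$, almost surely | 3 | 2 | 1 | 0 |

Thus the reflected equation never has four simultaneous zeros, and the drift $cu^{-3}$ prevents zeros exactly when $c\ge15/8$. For general $\sigma(0)\neq0$, divide $u$ by $|\sigma(0)|$, which replaces $c$ by $c/\sigma(0)^4$.

The proof of (a) also resolves a second critical case. For $\mathbb R^d$-valued stochastic heat equations, the critical dimension for hitting points is $6$. Points are polar in this dimension for the linear equation [MT, DMX1]. For nonlinear systems, polarity was known for $d>6$ with smooth elliptic coefficients [DKN], and for *almost every* point when $d=6$ [DMX2]. The sharp Hausdorff-measure bound of [DNP] does not decide the case $d=6$.

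**Theorem 2.** *Let $d\ge6$, and let $u$ be the $\mathbb R^d$-valued solution of $Lu=g(u)+\sigma(u)\xi$ on $(0,\infty)\times\mathbb R$. Here $\xi$ is $d$-dimensional white noise, $g$ and $\sigma$ are Lipschitz, and $u_0$ is bounded and continuous. If the matrix $\sigma(z)$ is invertible, then almost surely $u(t,x)\ne z$ for all $t>0$ and $x\in\mathbb R$.*

**Method.** We use the central idea of Salins [S]. For a decreasing drift, however singular, the map from the driving term to the solution is Lipschitz in the supremum norm. Noisy and controlled equations can therefore be compared uniformly over all initial data. Earlier forms of the estimate appear in [NP] and [DMZ, Lemma 3.6].

We apply this comparison at every scale near a zero. For (a), a control of finite energy transfers zeros of $u$ to a reversible solution, where a capacity estimate excludes them. This is related to the generalized couplings of [KS]. For (b), uniformity in the initial data allows a branching construction, in the spirit of Mueller's blow-up argument [M2].

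Throughout, $C,a$ denote positive constants, and times are bounded by a fixed $T\ge1$. For $p=(t,x)$ and $p'=(t',x')$ we write

$$|p-p'|=|t-t'|^{1/2}+|x-x'|,\qquad Q_\ell(p)=[t-\ell^2,t]\times[x-\ell,x+\ell].$$

## 2. The solution map

Let $Q$ be a space-time box with parabolic boundary $\partial_pQ$ (bottom and sides). Differential inequalities hold in the sense of distributions, and $h$ is *caloric* if $Lh=0$. We use the maximum principle in this form: if $\phi$ is continuous, $\phi\le0$ on $\partial_pQ$, and $L\phi\le0$ on $\{\phi>0\}$, then $\phi\le0$.

A continuous $v\ge0$ has *driver* $z\in C(Q)$ if $L(v-z)=cv^{-3}+\eta$. Here $cv^{-3}$ is locally integrable (and is $0$ if $c=0$), and $\eta\ge0$ is a Radon measure on the interior of $Q$ carried by $\{v=0\}$. Drivers may be changed by caloric functions. If $v_1,v_2$ have drivers $z_1,z_2$, then monotonicity of the drift gives

$$L(v_1-v_2-z_1+z_2)\le0\quad\text{on }\{v_1>v_2\}.\tag2$$

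In particular we have *comparison*: if $L(z_1-z_2)\le0$ and $v_1\le v_2$ on $\partial_pQ$, then $v_1\le v_2$.

**Lemma 3.** *(i) Let $w$ be continuous, with $Lw\ge0$ and $|z_1-z_2|\le w$. Suppose that $v_1\le v_2$ on $\partial_pQ$, or that $v_j=z_j$ there for $j=1,2$. Then $v_1\le v_2+2w$.*

*(ii) If $z\in C(Q)$ is nonnegative on $\partial_pQ$, there is a unique function $\mathcal Mz$ with driver $z$ that equals $z$ on $\partial_pQ$. Moreover $\mathcal Mz\ge z$.*

*Proof.* (i) The function $\phi=v_1-v_2-z_1+z_2-w$ is nonpositive on $\partial_pQ$. Where $\phi>0$ we have $v_1>v_2$, so $L\phi\le0$ by (2). Hence $\phi\le0$.

(ii) Uniqueness follows from (i). Let $f_n(y)=ny^-+c(y^++1/n)^{-3}$, and solve $L(v_n-z)=f_n(v_n)$ with $v_n=z$ on $\partial_pQ$. Then $v_n\ge z$.

Given $\varepsilon>0$, choose a smooth $\tilde z$ within $\varepsilon$ of $z$. If $n\varepsilon\ge\|L\tilde z\|_\infty$, the maximum principle for $z-\tilde z-v_n-2\varepsilon$ gives $v_n\ge-3\varepsilon$. Where $v_m>v_n+3\varepsilon+1/n$, we then have $f_m(v_m)\le cv_m^{-3}\le f_n(v_n)$. So $v_m\le v_n+3\varepsilon+1/n$ for all $m$, and $v_n$ converges uniformly to some $v\ge0$.

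The nonnegative distribution $L(v-z)$ is a Radon measure. It dominates $cv^{-3}$ by Fatou's lemma, and it equals $cv^{-3}$ on $\{v>0\}$. ∎

We need two consequences, for boxes starting at time $0$. If $h\ge0$ is caloric, the maximum principle gives

$$h\le\mathcal Mh\le h+(4ct)^{1/4},\tag3$$

because $(4ct)^{1/4}$ solves $y'=cy^{-3}$. Next define

$$w_{\ell,y}(x)=\ell^{1/2}+\ell^{-1/2}|x-y|,\qquad \|z\|_{\ell,y}=\sup_{t\le\ell^2,\;x\in[0,1]}\frac{|z(t,x)|}{w_{\ell,y}(x)} .$$

The function $\tilde w=\ell^{-1/2}(\ell^2+t+(x-y)^2)^{1/2}$ satisfies $L\tilde w\ge0$. It is within a factor $\sqrt2$ of $w_{\ell,y}$ for $t\le\ell^2$. Lemma 3 therefore gives

$$\|\mathcal Mz_1-\mathcal Mz_2\|_{\ell,y}\le4\|z_1-z_2\|_{\ell,y}.\tag4$$

Let $P_t$ be the Dirichlet heat semigroup on $[0,1]$, and let $G*$ denote space-time convolution with its kernel. Equation (1) means

$$u=\mathcal M(Pu_0+Z+D),\qquad Z=G*\xi,\qquad D=G*[g(u)+(\sigma(u)-1)\xi].$$

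Since $\mathcal M$ is $2$-Lipschitz, the Picard iteration of [S, §7] gives a unique continuous adapted solution. It is a Markov process.

The *additive solution* on an interval $J$, with boundary value $m\ge0$ and initial value $\omega$, is $\mathcal M(m+P^J(\omega-m)+G^J*\xi)$. It depends only on its data and on the noise in its box, and it is increasing in $m,\omega,\xi$. If $J\subset[0,1]$, it has driver $Z$. The additive equation is invariant under $V\mapsto\ell^{-1/2}V(\ell^2t,\ell x)$.

## 3. Preliminary estimates

### Regularity

For predictable $\theta$ with $|\theta|\le1$ and any $q\ge2$, the field $X=G*(\theta\xi)$ satisfies the standard bound

$$\|X(p)-X(p')\|_{L^q(\mathbb P)}\le C_q|p-p'|^{1/2}.\tag5$$

The field $G*\theta$ is Lipschitz for $|p-p'|$. Any continuous field that satisfies (5) and vanishes at time $0$ also satisfies

$$\mathbb E\|X\|_{\ell,y}^q\le C_q'.\tag6$$

Indeed, Kolmogorov's criterion bounds its supremum on $[0,\ell^2]\times[y+j\ell,y+(j+1)\ell]$ by $C\ell^{1/2}$ in $L^q$. This box contributes at most $C(1+|j|)^{-q}$ to (6).

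**Lemma 4.** *The field $Y=u-Pu_0$ satisfies (5) and (6), with constants independent of $u_0$. Hence $u$ is locally Hölder continuous on $(0,\infty)\times[0,1]$, of every order $\beta<1/2$ for $|p-p'|$.*

*Proof.* Compare $u$ with $\mathcal M(Pu_0)$ using (4) and (6), with $\ell=\sqrt t$ and $y=x$. Together with (3), this gives $\|Y(t,x)\|_{L^q}\le Ct^{1/4}$ uniformly in $u_0$. By the Markov property,

$$\|u_t(x)-P_{t-s}u_s(x)\|_{L^q}\le C(t-s)^{1/4}.\tag7$$

With $t_n=2^{-n}t$ we have the telescoping sum

$$Y_t=\sum_{n\ge1}P_{t_n}\big(u_{t-t_n}-P_{t_n}u_{t-2t_n}\big).$$

Since $\int|G_s(x,y)-G_s(x',y)|\,dy\le C\min(1,|x-x'|s^{-1/2})$,

$$\|Y_t(x)-Y_t(x')\|_{L^q}\le C\sum_n t_n^{1/4}\min(1,|x-x'|t_n^{-1/2})\le C|x-x'|^{1/2}.$$

Finally, $Y_t-Y_s=(u_t-P_{t-s}u_s)+(P_{t-s}Y_s-Y_s)$. Both terms have $L^q$ norm at most $C(t-s)^{1/4}$, by (7) and by the spatial bound for the odd periodic extension of $Y_s$. ∎

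The same proof applies to additive solutions with boundary value $m>0$.

**Lemma 5.** *Fix $\beta\in(1/3,1/2)$ and a compact box $\mathcal B\subset(0,\infty)\times(0,1)$. There is a random $\ell_*>0$ such that, for all $\ell\le\ell_*$ and $p\in\mathcal B$:*

*(i) the oscillation of $u$ on $Q_\ell(p)$ is at most $\ell^\beta$;*

*(ii) if $u(p)\le\ell^\beta$, then on $Q_\ell(p)$ the function $u$ has a driver $Z+e$ with $|e|\le\ell^{3/4}$.*

*Proof.* Part (i) follows from Lemma 4. Put

$$N_n=G*\big[(\sigma(u)-1)1_{\{u\le2^{-n/3}\}}\xi\big].$$

By (5), its Hölder seminorm of order $0.49$ has mean at most $C2^{-n/3}$. By Borel–Cantelli, this seminorm is at most $2^{-0.3n}$ for large $n$.

Let $2^{-n-1}<\ell\le2^{-n}$ be small. In case (ii), $u\le2\ell^\beta\le2^{-n/3}$ on $Q_\ell(p)$. The local property of stochastic integrals, applied to a countable dense family of test functions, shows that $D-G*g(u)-N_n$ is caloric there. Let $e$ be $N_n+G*g(u)$ minus its value at $p$. Then $|e|\le C\ell^{0.79}\le\ell^{3/4}$. ∎

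### Bessel bridges

We use the following facts about the $\delta$-dimensional Bessel process $dR=dB+\frac{\delta-1}{2R}ds$; see [RY, Ch. XI]. Its transition density is $\kappa_s(x,y)y^{\delta-1}$. The kernel $\kappa$ is symmetric, continuous and strictly positive for $s>0$ and $x,y\ge0$, and $\kappa_s\le Cs^{-\delta/2}$.

**(B1)** On $[0,s]$ with $s<S$, the bridge from $x$ to $y$ of length $S$ has density $\kappa_{S-s}(R_s,y)/\kappa_S(x,y)$ with respect to $R$ started at $x$. Its reversal is the bridge from $y$ to $x$.

**(B2)** $\sup_{[0,s]}R\le R_0+2\sup_{[0,s]}|B|+\delta\sqrt s$. To see this, integrate the SDE from the last visit to $[0,\sqrt s]$.

**(B3)** $\mathbb P_x(\inf R\le r)\le(r/x)^{\delta-2}$.

Applying (B1) and (B2) to each half of a bridge shows that its supremum has bounded mean. This is uniform over bounded endpoints and over lengths in compact subsets of $(0,\infty)$.

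For $m>0$, the additive solution on $J$ is reversible for the law $\mu$ of the Bessel bridge from $m$ to $m$ [Z1, Z2]. Let $U$ be the stationary solution. If $F$ is a $C_b^2$ function of finitely many $\langle\omega,h_j\rangle$, with $h_j\in C_c^\infty$, the Lyons–Zheng inequality [LZ] reads

$$\mathbb E\sup_{t\le T}F(U_t)^2\le C_T\int\big(F^2+\|\nabla F\|_{L^2}^2\big)\,d\mu.\tag8$$

Both facts can be read off from the penalization in Lemma 3. With drift $f_n$ the equation is a reversible gradient system. Its forward and backward Itô martingales $M,\hat M$ satisfy

$$F(U_t)-F(U_0)=\tfrac12M_t-\tfrac12(\hat M_T-\hat M_{T-t}),$$

and Doob's inequality gives (8). As $n\to\infty$ the solutions converge uniformly. The invariant laws converge in total variation to the Brownian bridge reweighted by $1_{\{\omega\ge0\}}\exp(-c\int\omega^{-2})$, which is $\mu$.

## 4. Small values and the upper bound on dimension

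Fix $0<t_0<T$ and disjoint nondegenerate compact intervals $I_1,\dots,I_k\subset(0,1)$. Put

$$\rho_t=\max_i\min_{I_i}u_t .$$

Countably many such choices suffice to place any $k$ simultaneous zeros in the interiors of the boxes $[t_0,T]\times I_i$. We apply Lemma 5 with $\mathcal B$ containing these boxes.

**Proposition 6.** *Let $0<\gamma<\delta$, let $\beta$ be close enough to $1/2$, and put $\Omega_j=\{\ell_*\ge1/j\}$. Then for $t\in[t_0,T]$, $x_i\in I_i$ and $r>0$,*

$$\mathbb P\big(\Omega_j;\ u(t,x_i)\le r\text{ for all }i\big)\le C_jr^{k\gamma}.$$

*Proof.* Choose $\beta$ and $\varepsilon\in(0,1/4)$ with $\delta(3\beta-1-\varepsilon)/2>\gamma/4$.

*One scale.* Let $\lambda=\ell^{1+\varepsilon}$, and let $V$ be the additive solution on $J=[x-\lambda,x+\lambda]$ with zero data. We claim that, for small $\ell$ and $\tau\ge\ell^2/2$,

$$\mathbb P\big(V(\tau,x)\le4\ell^{3\beta/2}\big)\le C\ell^{\delta(3\beta-1-\varepsilon)/2}\le\ell^{\gamma/4}.\tag9$$

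Let $U$ be stationary on $J$, with boundary value $\ell$ and the same noise. Lemma 3 gives $U\le V+2w$, where $w=\ell+P^J(U_0-\ell)$. We have $\|P^J_\tau\|_{\infty\to\infty}\le C\exp(-a\ell^{-2\varepsilon})$ and $\mathbb E\|U_0\|_\infty\le C$. So $w(\tau,x)\le2\ell$, except with probability smaller than any power of $\ell$.

Apart from this exception, the event in (9) forces $U(\tau,x)\le8\ell^{3\beta/2}$. Since $\ell^2\le\lambda$, the density of $U(\tau,x)$ is

$$\kappa_\lambda(\ell,y)^2y^{\delta-1}/\kappa_{2\lambda}(\ell,\ell)\le C\lambda^{-\delta/2}y^{\delta-1}.$$

This proves (9).

*All scales.* We may assume that $j$ is large and $r^2\le1/j$. Choose $\ell_0\in(j^{-3/2},j^{-1}]$ and $N$ so that the sequence $\ell_{n+1}=\ell_n^{3/2}$ has $\ell_N=r^2$. For $n<N$, let $V^{n,i}$ be the additive solution with zero data on

$$[t-\ell_n^2,\,t-\ell_{n+1}^2]\times[x_i-\ell_n^{1+\varepsilon},\,x_i+\ell_n^{1+\varepsilon}].$$

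These solutions are independent. On the event in the proposition, Lemmas 5 and 3 give $V^{n,i}\le u+2\ell_n^{3/4}$, and hence

$$V^{n,i}(t-\ell_{n+1}^2,x_i)\le2\ell_{n+1}^\beta+2\ell_n^{3/4}\le4\ell_n^{3\beta/2}.$$

By (9), the probability is at most $\prod_{n<N}\ell_n^{k\gamma/4}=(r^2/\ell_0)^{k\gamma/2}$. ∎

On $\Omega_j$, for small $r$, the inequality $\min_{I_i}u_t\le r$ forces $u_t\le2r$ at some point of a fixed grid in $I_i$ of mesh $r^{1/\beta}$. Given $\varepsilon>0$, take $\gamma$ near $\delta$ and $\beta$ near $1/2$. Union bounds then give, for $t\in[t_0,T]$ and $x\in\bigcup I_i$,

$$\mathbb P(\Omega_j;\ \rho_t\le r)\le C_jr^{k(\delta-2)-\varepsilon},\tag{10}$$

$$\mathbb P(\Omega_j;\ \rho_t\vee u(t,x)\le r)\le C_jr^{k(\delta-2)+2-\varepsilon}.\tag{11}$$

If $\rho_t=0$, then $\rho\le\ell^\beta$ at the preceding point of a time grid of mesh $\ell^2\le\ell_*^2$. By (10), the expected number of grid intervals meeting $\{\rho=0\}$ is, on $\Omega_j$, at most $C_j\ell^{-2+\beta(k(\delta-2)-\varepsilon)}$. Letting $\varepsilon\downarrow0$ and $\beta\uparrow1/2$ proves $\dim_H\mathcal T_k\le d_k$ when $d_k>0$.

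## 5. Proof of Theorem 1(a)

Assume $k(\delta-2)\ge4$. Let $U$ be the stationary additive solution on $[0,1]$ with boundary value $1$ and noise $\xi$. Let $\mu$ be the law of $U_0$.

**Proposition 7.** *Almost surely there is no $t\in[t_0,T]$ at which $U_t$ has a zero in the interior of every $I_i$.*

*Proof.* For $s>0$, the bound on $\kappa_s$ gives $\sup_x\mathbb E_xR_s^{2-\delta}<\infty$. By (B1), (B3) and the Markov property across the gaps between the intervals,

$$\mu\big(\min_{I_i}\omega\le r\text{ for all }i\big)\le Cr^{k(\delta-2)}\le Cr^4\qquad(r\le1).\tag{12}$$

*Step 1: every zero is regular at most scales.* Fix a large $n_0$ and set

$$S_N(\omega,y)=\sum_{n=n_0}^N2^n\sup_{[y,\,y+4^{1-n}]}\omega .$$

The variables $O_m=2^m\operatorname{osc}_{[4^{-m},4^{1-m}]}B$ are i.i.d. with all exponential moments, and

$$\sum_{n=n_0}^N2^n\sup_{[0,4^{1-n}]}|B|\le2\sum_{m\ge n_0}\min(1,2^{N-m})\,O_m .$$

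So (B1), the Markov property at $y$, (B2) and the exponential Chebyshev inequality give, for $y\in\bigcup I_i$,

$$\mu\big(\omega(y)\le2^{-N},\ S_N(\omega,y)>\Lambda N\big)\le C^Ne^{-\Lambda N}.$$

Take a grid in $[t_0,T]\times\bigcup I_i$ with time mesh $16^{-2N}$ and space mesh $16^{-N}$, including the left endpoints. Fix a large constant $\Lambda$. By Borel–Cantelli, for all large $N$ the displayed event fails for $\omega=U_s$ at every grid point $(s,y)$.

Suppose $U(t,x)=0$ with $x\in I_i$. Take a neighbouring grid point $(s,y)$ with $y\in I_i$ and $y\le x$. For large $N$, Hölder continuity of order $1/3$ gives $U_s(y)\le2^{-N}$ and $\|U_t-U_s\|_\infty\le2^{-N}$. Hence

$$S_N(U_t,y)\le\Lambda N+2.\tag{13}$$

*Step 2: test functions.* Let $h_{n,j}$ be a smooth probability density supported in the cell $[j4^{-n},(j+1)4^{-n}]$, with $\|h_{n,j}\|_{L^2}\le C2^n$. Put

$$\Psi_n(\omega)=2^n\max_i\min_j\langle\omega,h_{n,j}\rangle,$$

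where the minimum is over cells contained in $I_i$. Compose $\Psi_n$ with a cutoff and mollify in its finitely many coordinates. This gives a smooth $F_n$ with values in $[0,1]$ such that

$$F_n=1\text{ on }\{\Psi_n\le2k\Lambda\},\qquad F_n=0\text{ on }\{\Psi_n\ge2k\Lambda+1\},\qquad\|\nabla F_n\|_{L^2}\le C4^n .$$

By (12), $F_n$ and $\nabla F_n$ vanish outside a set of measure at most $C16^{-n}$. Therefore

$$\int\big(F_nF_m+\|\nabla F_n\|\,\|\nabla F_m\|\big)\,d\mu\le C4^{-|n-m|}.$$

For $\bar F_N=N^{-1}\sum_{n=n_0}^NF_n$, inequality (8) gives $\mathbb E\sup_{t\le T}\bar F_N(U_t)^2\le C/N$. Thus $\liminf_N\sup_{t\le T}\bar F_N(U_t)=0$ almost surely.

Now suppose $U_t$ has a zero in the interior of every $I_i$. For each of these zeros, the interval $[y,y+4^{1-n}]$ in (13) lies in $I_i$ once $n$ exceeds a number independent of $N$. It also contains a cell. So (13) shows that at most $N/2+O(1)$ indices $n\le N$ have $\Psi_n(U_t)>2k\Lambda$. Hence $\liminf_N\bar F_N(U_t)\ge1/2$, a contradiction. ∎

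### Transferring zeros from $u$ to $U$

Define the predictable control

$$H(t,x)=(u(t,x)\vee\rho_t)^{-11/4}\quad\text{on }[t_0,T]\times\textstyle\bigcup I_i,$$

and $H=0$ elsewhere. The exponent in (11) is at least $6-\varepsilon>11/2$. Hence $\iint H^2<\infty$ almost surely.

For an integer $A\ge1$, let $V^A$ be the additive solution with the data of $U$ and noise $\xi-AH$. It has the continuous driver $Z-A\,G*H$, and $V^A\le U$ by comparison. Girsanov's theorem, applied after stopping when the energy of $H$ reaches a given level, shows that the law of $V^A$ is absolutely continuous with respect to that of $U$. So the conclusion of Proposition 7 holds for all $V^A$ simultaneously.

Suppose $u$ vanishes at points $p_i=(t,x_i)$ in the interiors of the boxes $[t_0,T]\times I_i$. Use Lemma 5 with $\beta=5/11$. There is $\ell_0>0$ such that, for $\ell\le\ell_0$, the following hold on each $Q_\ell=Q_\ell(p_i)$:

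- $u\vee\rho\le\ell^\beta$, and so $H\ge\ell^{-5/4}$;
- $u$ has a driver $Z+e$ with $|e|\le\ell^{3/4}$.

Choose a smooth $\psi:Q_\ell\to[0,1]$ that equals $0$ on $Q_{\ell/2}$ and $1$ on $\partial_pQ_\ell$, with $|L\psi|\le C_0\ell^{-2}$. Put $M=\max(4,\ell_0^{-3/4}\sup U)$ and take $A\ge C_0M$. We claim that

$$V^A\le u+M\ell^{3/4}\quad\text{on }Q_\ell,\qquad \ell=2^{-n}\ell_0,\ n\ge0.\tag{14}$$

This holds for $n=0$, because $V^A\le U$. Assume it at scale $\ell$, and set

$$\phi=V^A-u+e-\ell^{3/4}-M\ell^{3/4}\psi .$$

Then $\phi\le0$ on $\partial_pQ_\ell$. Where $\phi>0$ we have $V^A>u$, so (2) gives

$$L\phi\le-AH+C_0M\ell^{-5/4}\le0 .$$

Thus $\phi\le0$. On $Q_{\ell/2}$ this yields $V^A-u\le2\ell^{3/4}\le M(\ell/2)^{3/4}$, which proves (14).

Letting $\ell\to0$ gives $V^A(p_i)=0$ for every $i$. This has probability zero, so $\mathcal T_k=\emptyset$. ∎

## 6. Proof of Theorem 1(b)

It remains to prove the lower bound on the dimension. We follow profiles that lie below narrower and narrower cones $Kw_{\ell,y}$.

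**Lemma 8.** *There is $K_0=K_0(\delta)\ge1$ with the following property. Let $V$ be the additive solution on $[-1,1]$ with constant initial and boundary value $m>0$, and let*

$$\mathcal C_\varepsilon=\{\omega:\ \omega\le K_0w_{\varepsilon,y}\text{ for some }|y|\le1/2\}.$$

*There is $a_m>0$ such that $\mathbb P(V_t\in\mathcal C_\varepsilon)\ge a_m\varepsilon^{(\delta-2)/2}$ for all small $\varepsilon$ and all $t\in[1/2,1]$.*

*Proof.* Let $U$ be the stationary solution on $J=[-1,1]$ with boundary value $m+1$ and the same noise. Let $\mu$ be the law of $U_0$.

*Equilibrium estimate.* By (B2) and scaling, we can choose $K_0$ so that a Bessel process started in $[0,\sqrt\varepsilon]$ stays forever below $K_0w_{\varepsilon,0}$ with probability at least $3/4$.

Consider a bridge from such a point to $m+1$, of length in $[1/2,3/2]$. On $[0,\varepsilon^{1/4}]$ its density (B1) tends to $1$ in probability as $\varepsilon\to0$, uniformly over these bridges. Beyond this interval the cone exceeds $\varepsilon^{-1/4}$, while the supremum of the bridge has bounded mean. So, for small $\varepsilon$, the bridge stays below the cone with probability at least $1/2$.

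Let $X$ be the Lebesgue measure of $\{|y|\le1/2:\omega\le K_0w_{\varepsilon,y}\}$. Given $\omega(y)$, the two sides of $\omega$ are independent bridges. Hence

$$\mathbb E_\mu X\ge\tfrac14\inf_{|y|\le1/2}\mu(\omega(y)\le\sqrt\varepsilon)\ge a\varepsilon^{\delta/2}.$$

If $y$ and $y'$ are both counted by $X$, then $\omega(y),\omega(y')\le K_0\sqrt\varepsilon$. The bound on $\kappa_s$ gives

$$\mathbb E_\mu X^2\le C\varepsilon^{\delta/2}\int_0^1\min\big(1,(\varepsilon/s)^{\delta/2}\big)ds\le C\varepsilon^{\delta/2+1}.$$

By Cauchy–Schwarz, $\mu(\mathcal C_\varepsilon)\ge a\varepsilon^{(\delta-2)/2}$.

*Dynamics.* Let $E$ be the event that $G^J*\xi\ge2(m+1)\,G^J*1-1$ on $[0,1]\times J$. It is independent of $U_0$. It has positive probability, by the Cameron–Martin theorem and the positivity of centred Gaussian balls.

For $t\in[1/2,1]$ we have $2(G^J*1)_t\ge P^J_{1/2}1\ge P_t^J1$. Since $\mathcal Mz\ge z$, on $E$ we get

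$$U_t\ge(m+1)(1-P^J_t1)+(G^J*\xi)_t\ge m .$$

Comparison and reversibility now give

$$\mathbb P(V_t\in\mathcal C_\varepsilon)\ge\mathbb P(U_0\ge m,\,U_t\in\mathcal C_\varepsilon)=\mathbb P(U_0\in\mathcal C_\varepsilon,\,U_t\ge m)\ge\mu(\mathcal C_\varepsilon)\,\mathbb P(E).\qquad∎$$

**Proposition 9.** *Fix $K\ge2K_0$. There is $a_1>0$ such that, for every large $b$, there is $\ell(b)>0$ with the following property. Let $\ell\le\ell(b)$, and let $J_i=[y_i-\ell,y_i+\ell]$, $1\le i\le k$, be disjoint subsets of $(0,1)$. Suppose $u_0\le Kw_{\ell,y_i}$ for all $i$. Then, for each $t\in[\ell^2/2,\ell^2]$,*

$$\mathbb P\big(\forall i\ \exists y_i':\ |y_i'-y_i|\le\ell/2,\ \ u_t\le Kw_{\ell/b,\,y_i'}\big)\ge a_1b^{-k(\delta-2)/2}.$$

*Proof. Additive noise.* Let $\bar u=\mathcal M(Pu_0+Z)$. For $s\le\ell^2$ we have $P_sw_{\ell,y}\le2w_{\ell,y}$. Lemma 4 therefore gives

$$\mathbb E\|u\|_{\ell,y_i}^2+\mathbb E\|\bar u\|_{\ell,y_i}^2\le C_K.\tag{15}$$

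Choose $m$, independent of $\ell,b,y_i,u_0$, such that $E_0=\{\|\bar u\|_{\ell,y_i}\le m/2\text{ for all }i\}$ has probability at least $1/2$. Let $V^i$ be the additive solution on $J_i$ with initial and boundary value $m\sqrt\ell$. On $E_0$, comparison gives $\bar u\le V^i$ on $[0,\ell^2]\times J_i$.

Let $E_i$ be the event that $V^i_t\le K_0w_{\ell/b,y_i'}$ on $J_i$ for some $y_i'$ with $|y_i'-y_i|\le\ell/2$. The events $E_1,\dots,E_k$ are independent. By Lemma 8 and scaling, each has probability at least $a_mb^{-(\delta-2)/2}$.

All of $E_0,\dots,E_k$ are decreasing in the noise. Decreasing events are positively correlated: condition on the integrals of $\xi$ over dyadic cells, apply Harris's inequality, and refine the cells. Hence

$$\mathbb P(E_0\cap\dots\cap E_k)\ge\tfrac12a_m^kb^{-k(\delta-2)/2}.\tag{16}$$

On this intersection, $\bar u_t\le K_0w_{\ell/b,y_i'}$ on $J_i$. For large $b$ the same holds outside $J_i$, because there

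$$\bar u_t(x)\le m\ell^{-1/2}|x-y_i|\le2mb^{-1/2}w_{\ell/b,y_i'}(x).$$

*General coefficients.* We claim that $\|D\|_{\ell,y_i}\to0$ in probability as $\ell\to0$, uniformly over admissible $u_0$ and $y_i$. Itô's isometry, (15) and $|\sigma(u)-1|\le Cu$ give

$$\mathbb E\,D(s,x)^2\le C\ell\,w_{\ell,y_i}(x)^2\qquad(s\le\ell^2).$$

Extend $D$ by zero outside $[0,1]$. The rescaled fields $\ell^{-1/2}D(\ell^2s,y_i+\ell x)$ tend to zero pointwise in $L^2$ and satisfy (5) uniformly. So they tend to zero locally uniformly in probability. Distant boxes contribute uniformly little to the weighted norm, by the proof of (6). This proves the claim.

By (4) and the inequality $w_{\ell,y_i}\le2\sqrt b\,w_{\ell/b,y_i'}$,

$$u_t\le\bar u_t+8\sqrt b\,\|D\|_{\ell,y_i}\,w_{\ell/b,y_i'} .$$

Fix $b$. For small $\ell$, the probability that $8\sqrt b\,\|D\|_{\ell,y_i}>K_0$ for some $i$ is less than half the right side of (16). So we may take $a_1=a_m^k/4$. ∎

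### Starting the construction

Fix $0<\alpha<d_k$. For a small $\ell_0$ and an even integer $b$, let $\ell_n=\ell_0b^{-n}$. Define the closed sets

$$\mathcal G_n=\{\omega\in C^+:\ \forall i\le k\ \exists y_i:\ |y_i-4i\ell_0|\le\ell_0-\ell_n,\ \ \omega\le Kw_{\ell_n,y_i}\}.$$

We first choose $K$. Let $t_1\in(0,1]$. Since $Y_{t_1}(0)=0$, Lemma 4 gives $\mathbb E\sup_{x\le2^j\ell_0}|Y_{t_1}(x)|\le C(2^j\ell_0)^{1/2}$. Summing over dyadic ranges gives

$$\mathbb E\sup_x|Y_{t_1}(x)|/w_{\ell_0,0}(x)\le C,$$

uniformly in $u_0,t_1,\ell_0$. Also $P_{t_1}u_0\le w_{\ell_0,0}$ for small $\ell_0$, and $w_{\ell_0,0}\le(4k+1)w_{\ell_0,4i\ell_0}$. So there is $K\ge2K_0$, independent of $u_0$ and $t_1$, such that

$$\mathbb P(u_{t_1}\in\mathcal G_0)\ge\tfrac12\quad\text{for all sufficiently small }\ell_0.\tag{17}$$

Next put $\nu=b^2$, and choose $b$ so large that Proposition 9 applies and

$$\tfrac12a_1\nu^{d_k-\alpha}\ge2.\tag{18}$$

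Finally, take $\ell_0\le\ell(b)$ with $(4k+1)\ell_0<1$. Proposition 9 shows that, from any state in $\mathcal G_n$, the solution lies in $\mathcal G_{n+1}$ at each given time of $[\ell_n^2/2,\ell_n^2]$ with probability at least $a_1\nu^{d_k-1}$.

### Branching

Divide $[0,\ell_0^2]$ repeatedly into $\nu$ equal closed intervals, so that intervals of level $n$ have length $\ell_n^2$. Mark each interval of positive level with probability $\nu^{-\alpha}$, independently of everything else. Let $\Gamma$ be the set of limits of infinite nested chains of marked intervals starting at level $1$. This is the usual percolation test for dimension [H].

Fix $N$. Start the solution in $\mathcal G_n$ at the left endpoint of an interval of level $n\le N$. Call this interval *successful* if it contains nested marked intervals of levels $n+1,\dots,N$ such that the solution lies in $\mathcal G_{n'}$ at the left endpoint of the one of level $n'$. Let $\pi_n$ be the infimum of the probability of success over starting states in $\mathcal G_n$. Then $\pi_N=1$.

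For $n<N$, list the $\nu$ children in time order. Let $A_j$ be the event that child $j$ is marked and the solution lies in $\mathcal G_{n+1}$ at its left endpoint. By (18), $\sum_j\mathbb P(A_j)\ge2$. Let $S_j\subset A_j$ be the event that child $j$ is also successful, and let $S=\bigcup_jS_j$.

The events $S_i$ with $i<j$ depend only on the noise before child $j$ and on the marks in earlier children. The Markov property gives

$$\mathbb P(S)=\sum_j\mathbb P\Big(S_j\setminus\bigcup_{i<j}S_i\Big)\ge\pi_{n+1}\sum_j\mathbb P\Big(A_j\setminus\bigcup_{i<j}S_i\Big)\ge\pi_{n+1}\big(2-\nu\,\mathbb P(S)\big).$$

Thus $\pi_n\ge2\pi_{n+1}/(1+\nu\pi_{n+1})$. By backward induction, $\pi_0\ge1/\nu$ for every $N$.

By König's lemma, from any state in $\mathcal G_0$ there is an infinite such chain with probability at least $1/\nu$. At the left endpoint of its interval of level $n$, the minimum of $u$ over each $[(4i-1)\ell_0,(4i+1)\ell_0]$ is at most $K\ell_n^{1/2}$. So its limit belongs to the compact set $\mathcal T$ of times in $[0,\ell_0^2]$ at which $u$ vanishes in each of these $k$ intervals. Hence $\mathbb P(\mathcal T\cap\Gamma\ne\emptyset)\ge1/\nu$.

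An interval of length $r$ meets $\Gamma$ with probability at most $Cr^\alpha$. So $\Gamma$ almost surely misses any fixed set of dimension less than $\alpha$. Since $\Gamma$ and $\mathcal T$ are independent, $\mathbb P(\dim_H\mathcal T\ge\alpha)\ge1/\nu$.

Let $\tau\in(0,1]$, and apply (17) with $t_1=\tau/2$ and $\ell_0^2<\tau/2$. We obtain

$$\mathbb P\big(\dim_H(\mathcal T_k\cap(0,\tau))\ge\alpha\big)\ge\frac1{2\nu}\qquad\text{for every }u_0\in C^+ .$$

The bound depends on neither $\tau$ nor $u_0$. Split a bounded interval $I$ into $n$ short pieces. The Markov property gives

$$\mathbb P(\dim_H(\mathcal T_k\cap I)<\alpha)\le(1-1/(2\nu))^n\to0.$$

Taking rational $I$ and $\alpha\uparrow d_k$ completes the proof of Theorem 1. ∎

## 7. Proof of Theorem 2

Replacing $u$ by $\sigma(z)^{-1}(u-z)$, we may assume $z=0$ and $\sigma(0)=\mathrm{Id}$. Now let $G$ be the heat kernel on $\mathbb R$ and $Z=G*\xi$. Since $d\ge6$, almost surely $Z$ has no zero at positive times [MT, DMX1].

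Fix a compact box $\mathcal B\subset(0,T]\times\mathbb R$. The field $u$ has the usual Hölder regularity. The proof of Lemma 5 applies with $|u|$ in place of $u$ and $g(u)1_{\{|u|\le1\}}$ in place of $g(u)$. Its conclusion (ii) becomes $L(u-Z-e)=0$ on $Q_\ell(p)$, with $|e|\le\ell^{3/4}$.

*Small values.* We claim that, for $\gamma<d$, $\beta$ near $1/2$, and $(t,x)\in\mathcal B$,

$$\mathbb P(\Omega_j;\ |u(t,x)|\le r)\le C_jr^\gamma.\tag{19}$$

Use the parameters and scales of Proposition 6 with $\delta=d$. For $\ell=\ell_n$, $n<N$, put $s=t-\ell^3$. Let $V$ solve $LV=\xi$ on $[s-\ell^{2+2\varepsilon},s]\times[x-\ell,x+\ell]$, with zero lateral values and the same initial value as $u$.

On the event in (19), $u-V-e$ is caloric on this box. Its initial values are bounded by $\ell^{3/4}$ and its lateral values by $1$. The sides have caloric measure at most $C\exp(-a\ell^{-2\varepsilon})$ as seen from $(s,x)$. Since $|u(s,x)|\le2\ell^{3\beta/2}$, it follows that $|V(s,x)|\le5\ell^{3\beta/2}$.

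Given the past at the bottom of the box, $V(s,x)$ is Gaussian with covariance at least $a\ell^{1+\varepsilon}\mathrm{Id}$. The last inequality therefore has conditional probability at most $C\ell^{d(3\beta-1-\varepsilon)/2}\le\ell^{\gamma/4}$. The time intervals for different $n$ are disjoint, so these bounds multiply and give (19).

Take $\gamma>11/2$. Then $H=|u|^{-11/4}1_{\mathcal B}$ lies in $L^2$ almost surely. Moreover, $\partial\mathcal B$ is covered by $O(\ell^{-2})$ boxes $Q_\ell$, and $\beta\gamma>2$. So (19) also shows that $u$ almost surely has no zero on $\partial\mathcal B$.

*The control.* Let $\tau$ be the first time at which $u$ has a zero in $\mathcal B$. For an integer $A\ge1$ and $t<\tau$, solve

$$X=-G*\Phi,\qquad \Phi=AH\frac{\Delta}{\max(|\Delta|,|u|^2)},\qquad\Delta=Z+X-u .$$

Set $\Phi=0$ outside $\mathcal B$ and from time $\tau$ on. On compact time intervals before $\tau$, the nonlinearity is Lipschitz in $X$, so there is a unique adapted solution. Since $|\Phi|\le AH$, the field $X$ is continuous on $[0,T]\times\mathbb R$ and vanishes at spatial infinity. By Girsanov's theorem, $Z+X$ almost surely has no zero in $\mathcal B$, for every $A$.

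We use Kato's inequality $L|W|\le\langle W/|W|,LW\rangle$ on $\{W\ne0\}$. Where $|X|>\sup_{\mathcal B}|Z-u|$ we have $\langle X,\Phi\rangle\ge0$, so $L|X|\le0$. The maximum principle gives $|\Delta|\le2\sup_{\mathcal B}|Z-u|$ on $\mathcal B$, independently of $A$.

Suppose $u(p)=0$ at $p=(\tau,x)\in\mathcal B$. Then $p$ is an interior point. Take $\beta=5/11$ and $\ell_0,Q_\ell,e,\psi$ as in Section 5. Choose $M\ge8$, independent of $A$, with $|\Delta|\le M\ell_0^{3/4}$ on $\mathcal B$, and take $A\ge2C_0M$.

Assume $|\Delta|\le M\ell^{3/4}$ on $Q_\ell$, and set

$$\phi=|\Delta+e|-3\ell^{3/4}-M\ell^{3/4}\psi .$$

Then $\phi\le0$ on $\partial_pQ_\ell$. Where $\phi>0$ we have $|\Delta|\ge2\ell^{3/4}\ge\max(2|e|,|u|^2)$. There $|\Phi|=AH$, and the angle between $\Phi$ and $\Delta+e$ is at most $\pi/6$. Since $L(\Delta+e)=-\Phi$, on $\{\phi>0\}$ we get

$$L\phi\le-\tfrac12AH+C_0M\ell^{-5/4}\le0 .$$

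Hence $|\Delta|\le4\ell^{3/4}\le M(\ell/2)^{3/4}$ on $Q_{\ell/2}$. By induction $\Delta(p)=0$, so $(Z+X)(p)=0$. This has probability zero. Countably many boxes $\mathcal B$ cover $(0,\infty)\times\mathbb R$, and the theorem follows. ∎

## References

- [DKN] R. Dalang, D. Khoshnevisan, E. Nualart, Hitting probabilities for systems of non-linear stochastic heat equations with multiplicative noise, *PTRF* 144 (2009).
- [DMX1] R. Dalang, C. Mueller, Y. Xiao, Polarity of points for Gaussian random fields, *Ann. Probab.* 45 (2017).
- [DMX2] R. Dalang, C. Mueller, Y. Xiao, Polarity of almost all points for systems of nonlinear stochastic heat equations in the critical dimension, *Ann. Probab.* 49 (2021).
- [DMZ] R. Dalang, C. Mueller, L. Zambotti, Hitting properties of parabolic s.p.d.e.'s with reflection, *Ann. Probab.* 34 (2006), 1423–1450.
- [DNP] R. Dalang, D. Nualart, F. Pu, Sharp upper bounds on hitting probabilities for the solution to the stochastic heat equation on the line, arXiv:2508.11859.
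- [EZ] H. Elad Altman, L. Zambotti, Bessel SPDEs and renormalised local times, *PTRF* 176 (2020).
- [H] J. Hawkes, Trees generated by a simple branching process, *J. London Math. Soc.* 24 (1981).
- [KS] A. Kulik, M. Scheutzow, Generalized couplings and convergence of transition probabilities, *PTRF* 171 (2018).
- [LZ] T. Lyons, W. Zheng, A crossing estimate for the canonical process on a Dirichlet space and a tightness result, *Astérisque* 157–158 (1988).
- [M1] C. Mueller, Long-time existence for signed solutions of the heat equation with a noise term, *PTRF* 110 (1998).
- [M2] C. Mueller, The critical parameter for the heat equation with a noise term to blow up in finite time, *Ann. Probab.* 28 (2000).
- [MP] C. Mueller, É. Pardoux, The critical exponent for a stochastic PDE to hit zero, in *Stochastic Analysis, Control, Optimization and Applications*, Birkhäuser, 1999.
- [MT] C. Mueller, R. Tribe, Hitting properties of a random string, *Electron. J. Probab.* 7 (2002).
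- [NP] D. Nualart, É. Pardoux, White noise driven quasilinear SPDEs with reflection, *PTRF* 93 (1992).
- [RY] D. Revuz, M. Yor, *Continuous Martingales and Brownian Motion*, 3rd ed., Springer, 1999.
- [S] M. Salins, Systems of small-noise stochastic reaction-diffusion equations satisfy a large deviations principle that is uniform over all initial data, *Stochastic Process. Appl.* 142 (2021).
- [Z1] L. Zambotti, A reflected stochastic heat equation as symmetric dynamics with respect to the 3-d Bessel bridge, *J. Funct. Anal.* 180 (2001).
- [Z2] L. Zambotti, Integration by parts on δ-Bessel bridges, δ>3, and related SPDEs, *Ann. Probab.* 31 (2003).
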